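\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\bD}{\mathbb D}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\va}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\bf Proof}\ \ }

\begin{document}

\begin{center}
{\LARGE Multifractal spectrum of Loewner evolutions\\[4pt] driven by stable noise}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study Loewner evolutions with stationary independent increments in which
copies of a given hull are attached according to harmonic measure, their sizes
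having the L\'evy density $r^{-1-\alpha}$, $1<\alpha<2$. For every hull we
determine the almost sure integral means spectrum and the Hausdorff dimension of
the boundary in terms of one explicit integral. The dimension lies strictly
between $1$ and $2$. For vertical slits this solves the small particle limit of
the Hastings--Levitov model HL(0) with heavy tailed sizes. We also prove that
these almost sure spectra approximate the universal spectrum, uniformly on
bounded intervals.\\[10pt]
\emph{AMS subject classifications: Primary 60D05, Secondary 30C35, 60G52, 28A80}
\end{abstract}

\section{Introduction}

Let $\bH$ be the upper half plane and $\bD$ the unit disc. A real function
$(U_t)$ generates increasing hulls in $\overline\bH$ through the Loewner equation
\begin{equation}\label{leq}
\partial_tg_t(z)=\frac2{g_t(z)-U_t},\qquad g_0(z)=z .
\end{equation}
Brownian motion gives SLE \cite{RS}. Jumps of the driving function make the
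hulls branch, and driving processes with a stable component were studied in
\cite{RO,GW}. The existence of a c\`adl\`ag generating curve was treated by Guan
\cite{G} and by Chen and Rohde \cite{CR}, and for more general L\'evy processes
by Peltola and Schreuder \cite{PS}.

One reason for the interest in these hulls is an extremal problem. For a
univalent function $f$ on $\bD$ and $p\in\R$, set
\[
\beta_f(p)=\limsup_{\eta\downarrow0}
\frac{\log\int_{|\zeta|=1}|f'((1-\eta)\zeta)|^p\,|d\zeta|}{\log(1/\eta)},
\qquad B(p)=\sup_{f\ \mathrm{bounded}}\beta_f(p).
\]
The universal spectrum $B$ governs the coefficients of bounded univalent
functions \cite{CJ} and the multifractal structure of harmonic measure \cite{M}.
It is classical that $B(p)=p-1$ for $p\ge2$. It was recently proved that
$B(p)=|p|-1$ for $p\le-2$ and that $B(-1)<1/4$ \cite{O1,O2}; see also
\cite{BIPS}. The value of $B(p)$ for $0<|p|<2$ is unknown. Beliaev and Smirnov
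\cite{BS1,BS2} proposed L\'evy driven Loewner evolutions as a source of domains
whose spectrum is large and can be computed, and this proposal is among the
motivations of \cite{G}. A real L\'evy process has a defect for this purpose:
its jumps disappear at small scales under the Brownian scaling of (\ref{leq}).
For example, the hulls driven by a symmetric stable process have dimension one
\cite{CR}.

In this paper we carry out the proposal with L\'evy processes that take values
in the semigroup of conformal maps, where the jumps can be felt on all scales.
A \emph{particle} is a compact set $P\subset\overline\bH\cap\{|w|\le1\}$ that
meets $\bH$ and for which $\bH\setminus P$ is a simply connected domain. Let
$\varphi:\bH\to\bH\setminus P$ be the conformal map with $\varphi(w)-w\to0$ at
infinity. A hull generated by (\ref{leq}) with a step function is called a
\emph{finite forest}. We transfer the particle to the disc by
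$m(u)=(i-u)/(i+u)$. For $\theta\in[0,2\pi)$ and $0<r\le1/8$ set
\begin{equation}\label{Phi}
\varphi_r(u)=r\varphi(u/r),\quad
\psi_r=\frac{\varphi_r-\re\varphi_r(i)}{\im\varphi_r(i)},\quad
\Phi_{\theta,r}(z)=e^{i\theta}\,m\circ\psi_r\circ m^{-1}(e^{-i\theta}z).
\end{equation}
This is a univalent self-map of $\bD$. It fixes $0$ and attaches a copy of $P$
of size comparable to $r$ near $e^{i\theta}$.

Let $1<\alpha<2$ and let $\Pi$ be a Poisson point process on
$(0,\infty)\times[0,2\pi)\times(0,1/8]$ with intensity $dt\,\Lambda(d\theta,dr)$,
where
\[
\Lambda(d\theta,dr)=r^{-1-\alpha}\,d\theta\,dr .
\]
Let $f_T$ be the composition of the maps $\Phi_{\theta,r}$ over the points
$(t,\theta,r)\in\Pi$ with $t\le T$, earlier maps being placed on the left. The
composition converges (see Section 2). The domains $f_t(\bD)$ decrease, and the
increments $f_s^{-1}\circ f_t$ are stationary and independent. We call $(f_t)$
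the \emph{stable Loewner evolution} with particle $P$ and index $\alpha$.

For $p\in\R$ and $\beta\ge0$ define
\begin{equation}\label{Psi}
\Psi(p,\beta)=\int_\bH\left(|\varphi'(w)|^p
\Big(\frac{\im w}{\im\varphi(w)}\Big)^{\beta}-1\right)(\im w)^{\alpha-2}\,dA(w)
\in(-\infty,\infty],
\end{equation}
and let $\beta(p)=\inf\{\beta\ge0:\Psi(p,\beta)\le0\}$. Our main result is the
following.

\begin{theorem}\label{T1}
Let $P$ be any particle, $1<\alpha<2$ and $T>0$.

\noindent 1) For every $p\in\R$,
\[
\lim_{\eta\downarrow0}\frac{\log\bE\int_{|\zeta|=1}|f_T'((1-\eta)\zeta)|^p\,|d\zeta|}
{\log(1/\eta)}=\beta(p).
\]
2) Almost surely, for all $p\in\R$,
\[
\beta_{f_T}(p)=\beta^*(p):=\inf_{0<s\le1}\frac{\beta(sp)+1}{s}-1 .
\]
Moreover $\beta^*(p)=\beta(p)$ whenever $\beta(p)\ge|p|-1$.

\noindent 3) Almost surely, $f_T$ is H\"older continuous of every order less
than $(\alpha-1)/2$, and the Hausdorff dimension of $\partial f_T(\bD)$ is the
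unique solution $D$ of $\beta(D)=D-1$. We have $1<D<2$.
\end{theorem}

The second result shows that no larger class of domains is needed for the
extremal problem.

\begin{theorem}\label{T2}
1) For every particle, every $\alpha\in(1,2)$ and every $p\in\R$,
\begin{equation}\label{ineq}
\int_\bH\left(|\varphi'(w)|^p\Big(\frac{\im w}{\im\varphi(w)}\Big)^{B(p)}-1\right)
(\im w)^{\alpha-2}\,dA(w)\le0 ,
\end{equation}
and $B(p)$ is the smallest nonnegative exponent with this property.

\noindent 2) For all $\va,M>0$ there are a finite forest $P$ and an index
$\alpha\in(1,2)$ such that, for every $T>0$, almost surely
\[
B(p)-\va\le\beta_{f_T}(p)\le B(p),\qquad |p|\le M .
\]
\end{theorem}

Since $B(p)>p-1$ for $p<2$ \cite{JM}, the dimension $D$ comes arbitrarily close
to $2$, whereas the boundary of an SLE hull has dimension at most $3/2$. For
$p=-2$, (\ref{ineq}) and \cite{O1} give a form of Brennan's conjecture that
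contains no unspecified constant. Theorem \ref{T2} does not evaluate $B$. Its
particles are built from nearly extremal maps, and we do not claim that one
particle attains $B$. Our results also do not concern (\ref{leq}) with a real
L\'evy process as the driving function.

The closest earlier work is that of Beliaev and Smirnov on random conformal
snowflakes \cite{BS3}, which continues the fractal approximation of \cite{CJ,M}.
They prove that the \emph{average} spectrum of a snowflake can approach $B(p)$.
That spectrum is related to the leading eigenvalue of an integral operator,
which is estimated numerically. Here the eigenvalue problem is solved for every
particle, the evolution has independent increments in continuous time, and the
conclusions hold almost surely. Poisson compositions of conformal maps, built
from SLE excursions, also appear in Pete and Wu \cite{PW}. When $P$ is a vertical
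slit and only the sizes $r>\va$ are kept, $(f_t)$ is the Hastings--Levitov model
HL(0) \cite{HL} with random sizes. With particles of one size, HL(0) has
dimension one \cite{RZ} and its small particle limit is a disc \cite{NT}.
Theorem \ref{T1} shows that heavy tails produce a fractal limit and gives its
dimension.

We now describe the method. As in \cite{RS,G}, we pass to the backward flow. For
$s<t$ let $F_{s,t}$ be the composition of the maps with times in $(s,t]$, now
with later maps on the left, and let $F_t=F_{0,t}$. Reversing time in $\Pi$ shows
that $F_T$ and $f_T$ have the same law. The value of $T$ only affects constants,
so we take $T=1$ and write $F=F_1$. Set
\[
\rho(z)=1-|z|^2,\qquad Z_t=F_t(z).
\]
Seen from $Z_t$ and measured in units of the particle size, the arriving
particles have an intensity close to a multiple of
\[
\nu(dw)=(\im w)^{\alpha-2}\,dA(w).
\]
The multiple depends on $\rho(Z_t)$, but the measure $\nu$ does not. Hence the
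pair $(\log\rho(Z_t),\log|F_t'(z)|)$ is nearly a time changed L\'evy process, with
jumps
\[
h(w)=\log\frac{\im\varphi(w)}{\im w},\qquad b(w)=\log|\varphi'(w)|,
\]
and $\Psi$ is its Laplace exponent. This gives the upper bounds. For the lower
bounds we use a change of measure and the second moment method, a scheme familiar
from the multifractal analysis of SLE \cite{JL,GMS}. Here we only change the
intensity of the particles that fall near $Z_t$ and have size comparable to
$\rho(Z_t)$. The densities belonging to two points are then orthogonal
martingales until the points come close, and this makes the two point estimate
short.

Section 2 contains the derivative estimates and Section 3 the path properties
under the changed measure. Theorem \ref{T1} is proved in Section 4. The last
section gives the proof of Theorem \ref{T2} and an example. Constants $C,c$ may
depend on $P$, $\alpha$ and on the parameters $p,\beta,k$ when these occur. We
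often use the distortion theorem in the following form \cite{P}: if $G$ is
univalent in $\bD$, then $\log|G'|$ is Lipschitz for the hyperbolic metric, with
a universal constant.

\section{Derivative estimates}

\begin{Lemma}\label{L1}
1) We have $|\varphi(w)-w|\le C/(1+|w|)$, and $|\varphi'(w)-1|\le C|w|^{-2}$ for
$|w|\ge4$. Also
\begin{equation}\label{hb}
0<h(w)\le C(1+|w|)^{-2}\log(2+1/\im w).
\end{equation}
The constants are universal.

\noindent 2) The map $\varphi$ is a locally uniform limit of maps of finite
forests contained in a fixed disc. Moreover $|b|\le h$.

\noindent 3) The functions $h$ and $h^2$ are $\nu$-integrable, and
$\int b\,d\nu=0$.
\end{Lemma}
\pf We have $|\varphi(w)-w|\le3$ and $\varphi(w)=w+\int(x-w)^{-1}\mu(dx)$ for a
nonzero measure $\mu$ on $[-2,2]$ of mass at most one (cf.\ Section 3.4 of
\cite{Law}). This gives 1).

Surround $P\cup[-1,1]$ by simple arcs in $\{|w|<2\}$ that start on $\R$ and
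nearly return to it, so that their complements converge to $\bH\setminus P$ in
the sense of Carath\'eodory. Each arc is generated by (\ref{leq}) with a
continuous driving function, which we approximate uniformly by step functions.
The driving functions and capacities stay bounded, and so do the hulls (cf.\
Chapter 4 of \cite{Law}). The map of a finite forest is a composition of
translated and dilated copies of $\sqrt{w^2-4}$. For this map, with
$w=2\cosh(s+i\vartheta)$,
\begin{equation}\label{slit}
e^{h}=\coth s,\qquad
e^{2b}=\frac{\sinh^2s+\cos^2\vartheta}{\sinh^2s+\sin^2\vartheta},
\end{equation}
so $|b|\le h$. Both $b$ and $h$ are additive under composition, and 2) follows.

The integrability in 3) follows from (\ref{hb}) and $1<\alpha<2$. Since
$\log\varphi'(w)=O(|w|^{-2})$, its integral over each horizontal line vanishes by
Cauchy's theorem. \qed\medskip

The integrand $e^{pb-\beta h}-1$ in (\ref{Psi}) is at least $-(|p|+\beta)h$, so
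$\Psi$ is well defined. Let $\cK$ be the set of measurable functions
$k:\bH\to(0,\infty)$ for which $\log k$ is bounded and has compact support in
$\bH$. For $k\in\cK$ set
\[
H(k)=\int hk\,d\nu,\quad \chi(k)=\frac1{H(k)}\int bk\,d\nu,\quad
I(k)=\frac1{H(k)}\int(k\log k-k+1)\,d\nu .
\]
Then $I(k)\ge0$ and $-1\le\chi(k)<1$, because $b<h$ by the Schwarz--Pick lemma.

\begin{Lemma}\label{L2}
For $\beta\ge0$, we have $\Psi(p,\beta)\le0$ if and only if $\beta\ge\beta(p)$.
Moreover
\begin{equation}\label{leg}
\beta(p)=\sup_{k\in\cK}\,(p\chi(k)-I(k)),\qquad
\beta^*(p)=\sup_{k\in\cK,\ I(k)<1}(p\chi(k)-I(k)).
\end{equation}
In particular $\beta$ and $\beta^*$ are convex and $1$-Lipschitz. We have
$\beta(1)>0$ and $\beta(2)\le2-\alpha$, with $\beta(2)=2-\alpha$ if $P$ has zero
area.
\end{Lemma}
\pf We have $xk-(k\log k-k+1)\le e^x-1$, with equality for $k=e^x$. Take
$x=pb-\beta h$, and take $k=e^x$ on a large compact set and $k=1$ elsewhere. We
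obtain
\[
\Psi(p,\beta)=\sup_{k\in\cK}H(k)\big(p\chi(k)-I(k)-\beta\big).
\]
As $\chi(1)=I(1)=0$, this proves the first assertion and the formula for $\beta$.

The set of pairs $(\chi(k),y)$ with $k\in\cK$ and $y\ge I(k)$ is convex. Indeed,
$H$ and $H\chi$ are affine in $k$ and $HI$ is convex. The set contains $(0,0)$.
By Lagrange duality, the second supremum in (\ref{leg}) therefore equals
\[
\inf_{\mu\ge0}\sup_{k}\big(p\chi(k)-I(k)+\mu(1-I(k))\big)
=\inf_{\mu\ge0}\Big((1+\mu)\beta\Big(\frac p{1+\mu}\Big)+\mu\Big)=\beta^*(p).
\]

Since $\Psi(1,0)=\int(e^b-1-b)\,d\nu>0$, we have $\beta(1)>0$. Let
$B_R=\{w\in\bH:|w|<R\}$. The change of variables $w\mapsto\varphi(w)$ gives
\[
\Psi(2,2-\alpha)=\lim_{R\to\infty}\big(\nu(\varphi(B_R))-\nu(B_R)\big)=-\nu(P\cap\bH),
\]
because $\varphi(B_R)$ and $B_R\setminus P$ differ only inside a half annulus of
width $C/R$, whose measure is $O(R^{\alpha-2})$. Finally, $\Psi(2,\cdot)$ is
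strictly decreasing where it is finite. \qed\medskip

For $z\in\bD$ and a point $(\theta,r)$ we write from now on
\[
u=m^{-1}(e^{-i\theta}z),\qquad w=u/r,\qquad
\delta=\delta(z)=r+|z-e^{i\theta}|,\qquad \Phi=\Phi_{\theta,r}.
\]

\begin{Lemma}\label{L3}
There is a function $q=q(z,\theta,r)$ such that
\begin{equation}\label{jump}
\log|\Phi'(z)|=b(w)+q,\quad \log\frac{\rho(\Phi(z))}{\rho(z)}=h(w)+q,\quad
|q|+|\Phi(z)-z|\le\frac{Cr^2}{\delta}.
\end{equation}
There is a constant $C_0$ such that
\begin{equation}\label{far}
|\Phi'(z)-1|+\log\frac{\rho(\Phi(z))}{\rho(z)}\le\frac{Cr^2}{\delta^2}
\qquad\text{if }\delta\ge C_0r .
\end{equation}
\end{Lemma}
\pf We use the identities
\begin{equation}\label{mob}
m'(u)=\frac{-2i}{(u+i)^2},\qquad \rho(z)=\frac{4\im u}{|u+i|^2},\qquad
|z-e^{i\theta}|=\frac{2|u|}{|u+i|}.
\end{equation}
The last one gives $\delta\asymp(r+|u|)/(1+|u|)$. By Lemma \ref{L1},
$\varphi_r(i)=i+O(r^2)$ and
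\[
|\psi_r(u)-u|\le\frac{Cr^2(1+|u|)^2}{r+|u|},\qquad |\psi_r(u)+i|\asymp1+|u| .
\]
Hence $|\Phi(z)-z|=2|\psi_r(u)-u|/(|u+i|\,|\psi_r(u)+i|)\le Cr^2/\delta$. Also
$\Phi'(z)=\varphi'(w)Q$ and $\rho(\Phi(z))=\rho(z)e^{h(w)}|Q|$, where
\[
Q=\frac{(u+i)^2}{\im\varphi_r(i)\,(\psi_r(u)+i)^2},\qquad
|Q|\asymp1,\qquad |Q-1|\le\frac{Cr^2}{\delta}.
\]
Take $q=\log|Q|$. If $\delta\ge C_0r$ with $C_0$ large, then $|w|\ge4$ and
$|w|\ge c\delta/r$, so (\ref{far}) follows from Lemma \ref{L1}. \qed\medskip

By the Schwarz lemma, the maps $\Phi$ increase neither $|z|$ nor hyperbolic
distances. So deleting one point of $\Pi$ moves the image of a point with
$|z|\le R<1$ by a hyperbolic distance at most $C_Rr^2$. Almost surely
$\sum r^2<\infty$ on bounded time intervals. Thus the compositions over
$\{r>\va\}$ converge locally uniformly as $\va\downarrow0$. The limits are
univalent, since $0\ne\Phi'(0)=1+O(r^2)$. The processes $Z_t$ and
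$\log|F_t'(z)|$ are the absolutely convergent sums of their jumps, and
$\rho(Z_t)$ is nondecreasing.

For $0<d\le1$ set
\[
\omega_d(z)=\frac{r^2}{\delta(\delta+d)} .
\]
Since $\delta\ge c(r+|\theta-\arg z|)$, with angles measured on the circle,
\begin{equation}\label{ints}
\int\frac{r^2}\delta\,d\Lambda\le C,\qquad
\int\omega_d(z)\,d\Lambda\le C\int_0^\infty\frac{r^2}d\log\Big(1+\frac dr\Big)
\frac{dr}{r^{1+\alpha}}=Cd^{1-\alpha}.
\end{equation}
The next lemma is the reason why the model can be solved. Set
\[
\lambda(z)=2^\alpha(2/\rho(z)-1)^{\alpha-1}\asymp\rho(z)^{1-\alpha}.
\]

\begin{Lemma}\label{L4}
The image of $\Lambda$, restricted to $\{|u|\le1/2\}$, under
$(\theta,r)\mapsto w$ is $\lambda(z)J_z(w)\,\nu(dw)$, where $0\le J_z\le2$. As
$\rho(z)\to0$, we have $J_z(w)\to1$ and the corresponding size $r$ tends to $0$,
locally uniformly in $w$. Moreover
\begin{equation}\label{err}
\lambda(z)\int h\,|J_z-1|\,d\nu\le C\lambda(z)^{1/2},\qquad
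\int_{\{|u|>1/2\}}h(w)\,d\Lambda\le C .
\end{equation}
\end{Lemma}
\pf Let $A=2/\rho(z)-1$ and write $u=se^{i\vartheta}$. By (\ref{mob}), as
$\theta$ varies, $u$ runs over the circle
\[
s+1/s=2A\sin\vartheta ,
\]
and $d\theta=\rho(z)|du|/(2|z|\im u)$. The part $s<1$ of this circle is
parametrized by $\vartheta$. Differentiating the equation of the circle gives
$|du|=2\sqrt{A^2-1}\,s^2(1-s^2)^{-1}d\vartheta$, and $\sqrt{A^2-1}=2|z|/\rho(z)$.
Hence
\[
d\theta=\frac{2s\,d\vartheta}{(1-s^2)\sin\vartheta}.
\]
With $r=s/|w|$ we have $r^{-1-\alpha}dr=s^{-\alpha}|w|^{\alpha-1}d|w|$, while
$\nu(dw)=|w|^{\alpha-1}(\sin\vartheta)^{\alpha-2}d|w|\,d\vartheta$. As
$s\sin\vartheta=(1+s^2)/(2A)$, the density of the image measure with respect to
$\nu$ is
\[
2^\alpha A^{\alpha-1}\,\frac{(1+s^2)^{1-\alpha}}{1-s^2}
\]
on the set where $s\le1/2$ and $s/|w|\le1/8$. It is zero elsewhere.

Now $s\le1/(A\sin\vartheta)$ and $r\le1/(A\im w)$. This proves the convergence,
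and also that
\[
|J_z(w)-1|\le C\min\{1,(A\sin\vartheta)^{-2}\}+C1_{\{\im w<8/A\}}.
\]
Let $a=(\alpha-1)/2$. By (\ref{hb}), $h\le C(1+|w|)^{-2}(1+(\im w)^{-a})$.
Integrating the first term in polar coordinates and the second in Cartesian
coordinates, we get $\int h|J_z-1|\,d\nu\le CA^{-a}$. This is the first
inequality in (\ref{err}). If $|u|>1/2$, then $h(w)\le Cr^2$, which gives the
second. \qed

\begin{proposition}\label{upper}
If $\beta>\beta(p)$, then $\bE|F_t'(z)|^p\le C\rho(z)^{-\beta}$ for $z\in\bD$ and
$0\le t\le1$.
\end{proposition}
\pf Let $j=e^{pb-\beta h}$. Then $j-1\in L^1(\nu)$ and $\Psi(p,\beta)<0$. By
(\ref{jump}), the drift of $M_t=|F_t'(z)|^p\rho(Z_t)^{-\beta}$ is $M_tL(Z_t)$,
where
\[
L(z)=\int(j(w)-1)e^{(p-\beta)q}\,d\Lambda+\int(e^{(p-\beta)q}-1)\,d\Lambda .
\]
The second integral is bounded by (\ref{ints}). The part $\{|u|>1/2\}$ of the
first is bounded by (\ref{err}). The remaining part is $O(\lambda(z))$. Since
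$|q|\le Cr$, Lemma \ref{L4} and dominated convergence show that it equals
$\lambda(z)(\Psi(p,\beta)+o(1))$ as $\rho(z)\to0$. Thus $L\le C$ on $\bD$, and
$e^{-Ct}M_t$ is a nonnegative supermartingale. Finally $|F_t'(z)|^p\le M_t$.
\qed

\section{Paths of the backward flow}

Fix $k\in\cK$ and write $H,\chi,I$ for $H(k),\chi(k),I(k)$. Set
$k_z(\theta,r)=k(w)$ if $|u|\le1/2$, and $k_z(\theta,r)=1$ otherwise. By
(\ref{mob}), there is a constant $C_1$ such that
\begin{equation}\label{local}
k_z(\theta,r)\ne1\quad\Longrightarrow\quad|z-e^{i\theta}|<C_1\rho(z).
\end{equation}
For the flow $Z_t=F_t(z)$ define
\[
N_t=\exp\Big\{\sum_{(s,\theta,r)\in\Pi,\ s\le t}\log k_{Z_{s-}}(\theta,r)
-\int_0^t\!\!\int(k_{Z_s}-1)\,d\Lambda\,ds\Big\}.
\]
The function $\log k$ is bounded and
$\Lambda\{k_{Z_s}\ne1\}\le C\lambda(Z_s)\le C\lambda(z)$. So $N$ is a martingale
with mean one. Under the measure $d\bQ_z=N_1\,d\bP$, the point process $\Pi$ has
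compensator $k_{Z_{t-}}\,dt\,d\Lambda$ on $[0,1]$. This is Girsanov's theorem for
random measures (cf.\ Chapter III of \cite{JS}). The choice $k=1$ gives
$\bQ_z=\bP$.

\begin{Lemma}\label{height}
For each $n>0$ there is a constant $C_n$ such that
\[
\bE_{\bQ_z}\,\rho(Z_t)^{-n}\le C_nt^{-n/(\alpha-1)},\qquad z\in\bD,\ 0<t\le1 .
\]
\end{Lemma}
\pf Consider the points for which $w$ lies in a fixed closed disc in $\bH$. By
(\ref{jump}) and Lemma \ref{L4}, when $\rho(Z_t)$ is small they arrive at rate at
least $c\rho(Z_t)^{1-\alpha}$ and multiply $\rho(Z_t)$ by at least $1+c$. No jump
decreases $\rho(Z_t)$. Let $y(t)$ be the expectation in the lemma. By Jensen's
inequality, $y'\le C-c\,y^{1+(\alpha-1)/n}$, with constants depending on $n$.
This gives the bound for every initial value. \qed\medskip

The next lemma is deterministic. For $0<d\le1/2$ and $\tau>0$ set
\[
A(z)=A_{d,\tau}(z)=\sum_{(t,\theta,r)\in\Pi,\ t\le\tau}\omega_d(Z_{t-}).
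\]
We write $Z_t'=F_t(z')$ for the flow of a second point.

\begin{Lemma}\label{det}
There is $c_0>0$ with the following property. Suppose that $A(z)\le c_0$ and
$\rho(z)\le2d$. Then for $t\le\tau$:

\noindent 1) $\rho(Z_t)\le\rho(z)+Cd\,A(z)$.

\noindent 2) If $A(z')\le c_0$ and $|z-z'|\ge d$, then $|Z_t-Z_t'|\ge d/2$.

\noindent 3) If $z=(1-\eta)\zeta$ and $z'=(1-d)\zeta$, where $|\zeta|=1$ and
$\eta\le d/2$, then $|Z_t-Z_t'|\le2d$ and $1/2\le|F_t'(z')|\le2$.
\end{Lemma}
\pf We first consider one jump, from the position $z$, with $\omega_d(z)\le c_0$.
If $\delta(z)>d$ and $c_0$ is small, then $\delta(z)\ge2C_0r$. Using (\ref{jump})
when $\delta(z)\le d$ and (\ref{far}) when $\delta(z)>d$, we obtain
\begin{equation}\label{one1}
\rho(\Phi(z))-\rho(z)\le Cd\,\omega_d(z)\qquad\text{if }\rho(z)\le4d .
\end{equation}
Next let $\ell=|z-z'|\ge d/4$. We claim that
\begin{equation}\label{one2}
|(\Phi(z)-z)-(\Phi(z')-z')|\le C\ell\,(\omega_d(z)+\omega_d(z')).
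\end{equation}
If $\delta(z)\le4\ell$, then $\delta+d\le9\ell$ at both points, and we apply
(\ref{jump}) to each of them. If $\delta(z)>4\ell$, then $\delta(z)>d$, and we
integrate (\ref{far}) along the segment $[z,z']$. This proves (\ref{one2}).
Finally, suppose that $\rho(z')\ge d$ and $\ell\le2d$. Then $\delta(z')\ge d/2$,
so $\delta(z)+d\le7\delta(z')$. Hence $r^2/\delta(z')^2\le C\omega_d(z)$, and
(\ref{far}) gives
\begin{equation}\label{one3}
\omega_d(z')+\big|\log|\Phi'(z')|\big|\le C\omega_d(z).
\end{equation}

Now we sum over the jumps, up to the first time at which one of the conditions
on $\rho$ or $\ell$ fails. For small $c_0$, (\ref{one1}) keeps $\rho(Z_t)$ below
$3d$ and gives 1). By (\ref{one2}), $\log|Z_t-Z_t'|$ changes by at most
$C(A(z)+A(z'))$, which gives 2). In 3), the initial distance lies in $[d/2,d]$
and $\rho(Z_t')\ge d$ for all $t$. So (\ref{one2}) and (\ref{one3}) show that
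$\log|Z_t-Z_t'|$ and $\log|F_t'(z')|$ change by at most $CA(z)$. \qed\medskip

Fix a small $\va>0$ and set $t(d)=d^{\alpha-1+\va}$. A number of the form
$2^{-n}$ is called dyadic. Let $\eta<d_1$ be dyadic, let $|\zeta|=1$ and let
$z=(1-\eta)\zeta$. Set
\[
X_t^1=\log|F_t'(z)|-\chi\log\rho(Z_t),\qquad X_t^2=\log N_t-I\log\rho(Z_t).
\]
Let $G(\zeta)$ be the event that
\[
\rho(Z_1)\ge d_1^\va,\qquad |X_1^j-X_0^j|\le\va\log(1/\eta)\quad(j=1,2),
\]
and that for all dyadic $d\in[\eta,d_1]$ and $j=1,2$,
\begin{equation}\label{good}
A_{d,t(d)}(z)\le d^{\va/2},\quad \rho(Z_{t(d)})\ge d^{1+2\va/(\alpha-1)},\quad
|X_1^j-X_{t(d)}^j|\le\va\log(1/d).
\end{equation}
In what follows, the constants in $O(\va)$ and $C\va$ do not depend on $\va$.

\begin{proposition}\label{typ}
If $d_1=d_1(k,\va)$ is small enough, then $\bQ_z(G(\zeta))\ge1/2$ for all dyadic
$\eta<d_1$. On $G(\zeta)$ we have
\begin{align}
&N_1\le\eta^{-I-C\va},\qquad N_1/N_{t(d)}\le d^{-I-C\va},\label{Nb}\\
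&|F'((1-d)\zeta)|=d^{-\chi+O(\va)},\label{Fb}
\end{align}
for all dyadic $d\in[\eta,d_1]$.
\end{proposition}
\pf By (\ref{ints}), $\bE_{\bQ_z}A_{d,t(d)}(z)\le Cd^{\va}$. So the first
condition in (\ref{good}) fails with probability at most $Cd^{\va/2}$. By Lemma
\ref{height},
\begin{equation}\label{lam}
\bE_{\bQ_z}\lambda(Z_t)\le C\min\{t^{-1},\eta^{1-\alpha}\}.
\end{equation}
Hence the second condition fails with probability at most $Cd^{\va}$, and
$\rho(Z_1)<d_1^\va$ has probability at most $Cd_1^{\va(\alpha-1)}$. These bounds
have a small sum over the dyadic $d\le d_1$.

We turn to $X^j$. The functions $|b|k$, $hk$ and $k\log k-k+1$ are bounded by
$Ch$. By (\ref{jump}), (\ref{ints}) and Lemma \ref{L4}, the drifts of
$\log\rho(Z_t)$, $\log|F_t'(z)|$ and $\log N_t$ under $\bQ_z$ are respectively
\[
\lambda H+O(\lambda^{1/2}),\qquad \lambda H\chi+O(\lambda^{1/2}),\qquad
\lambda HI+O(\lambda^{1/2}),
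\]
where $\lambda=\lambda(Z_t)$. Since $h^2\in L^1(\nu)$, their predictable
quadratic variations grow at rate at most $C\lambda$. The main terms cancel in
$X^j$. By (\ref{lam}), $X^j$ is therefore the sum of a process whose total
variation on $[0,1]$ has expectation at most $C$, and a martingale. The increment
of this martingale has variance at most $C\log(1/t)$ over $[t,1]$, and at most
$C\log(1/\eta)$ over $[0,1]$. Group the scales $d=2^{-n}$ into blocks
$2^l\le n<2^{l+1}$. By the inequalities of Doob and Markov, the third condition
in (\ref{good}) fails somewhere in the block $l$ with probability at most
$C\va^{-2}2^{-l}$. This is summable in $l$. The condition on $X_1^j-X_0^j$ fails
with probability at most $C\va^{-2}/\log(1/\eta)$. Thus $\bQ_z(G(\zeta))\ge1/2$
for small $d_1$.

On $G(\zeta)$, Lemma \ref{det} gives $\rho(Z_{t(d)})\le3d$. Hence
\[
\log\frac{\rho(Z_1)}{\rho(Z_{t(d)})}=(1+O(\va))\log\frac1d,\qquad
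\log\frac{\rho(Z_1)}{\rho(z)}=(1+O(\va))\log\frac1\eta .
\]
The bounds on $X^2$ now give (\ref{Nb}). The bounds on $X^1$ give (\ref{Fb}) for
$d=\eta$, and also
\[
|F_{t(d),1}'(Z_{t(d)})|=d^{-\chi+O(\va)}.
\]
For $d\ge2\eta$, let $z'=(1-d)\zeta$. By Lemma \ref{det} and (\ref{good}), the
hyperbolic distance between $Z_{t(d)}$ and $Z'_{t(d)}$ is at most
$C+C\va\log(1/d)$, and $|F_{t(d)}'(z')|\asymp1$. The distortion theorem for
$F_{t(d),1}$ and the chain rule give (\ref{Fb}). \qed

\begin{proposition}\label{set}
Suppose that $I<1$ and that $\va$ is small. Let $E$ be the closed set of
$\zeta\in\partial\bD$ such that
\[
d^{-\chi+C\va}\le|F'((1-d)\zeta)|\le d^{-\chi-C\va}
\qquad\text{for all dyadic }d\le d_1,
\]
where $C$ is the constant implicit in (\ref{Fb}). Then, with positive
probability, $\dim_HE\ge1-I-C'\va$, where $C'$ does not depend on $\va$.
\end{proposition}
\pf Let $N$ and $N'$ be the martingales belonging to $z=(1-\eta)\zeta$ and
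$z'=(1-\eta)\zeta'$. We show that, for small $\eta$,
\begin{equation}\label{two}
\bE\big[N_1N_1';\,G(\zeta)\cap G(\zeta')\big]\le
C_\va\,(\eta+|\zeta-\zeta'|)^{-I-C\va}.
\end{equation}
Let $L$ be a large constant. If $|z-z'|<L\eta$, then (\ref{two}) follows from the
first bound in (\ref{Nb}) and $\bE N_1=1$.

Otherwise, let $d$ be the largest dyadic number not exceeding
$\min\{|z-z'|,d_1\}$. Then $d\ge L\eta/2$. Define
\[
\sigma=t(d)\wedge\inf\{t:|Z_t-Z_t'|\le C_1(\rho(Z_t)+\rho(Z_t'))\}.
\]
By (\ref{local}), $N$ and $N'$ have no common jump up to time $\sigma$. They are
martingales of finite variation, so $(NN')_{t\wedge\sigma}$ is a nonnegative
local martingale and $\bE[N_\sigma N_\sigma']\le1$. On $G(\zeta)\cap G(\zeta')$,
Lemma \ref{det} gives for $t\le t(d)$
\[
|Z_t-Z_t'|\ge d/2,\qquad
\rho(Z_t)+\rho(Z_t')\le4\eta+Cd^{1+\va/2}\le(8/L+Cd_1^{\va/2})\,d .
\]
Thus $\sigma=t(d)$ on this event, provided that $L$ is large and $d_1$ is small.
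By (\ref{Nb}) and the martingale property of $N$, the left side of (\ref{two}) is
at most
\[
d^{-I-C\va}\,\bE\big[N_1N'_{t(d)};\,\sigma=t(d)\big]
\le d^{-I-C\va}\,\bE[N_\sigma N_\sigma']\le d^{-I-C\va}.
\]
This proves (\ref{two}).

Consider the random measures $\mu_\eta(d\zeta)=N_11_{G(\zeta)}|d\zeta|$. By
Proposition \ref{typ}, their total mass has mean at least $\pi$. Let
$0<a<1-I-C\va$. By (\ref{two}), the expectation of the energy
$\iint|\zeta-\zeta'|^{-a}d\mu_\eta\,d\mu_\eta$ is bounded uniformly in $\eta$, and
so is the second moment of the mass. By the inequalities of Paley--Zygmund and
Markov, there are $c,K>0$ such that, with probability at least $c$, the mass is
at least $1$ and the energy is at most $K$. By Fatou's lemma, with probability at
least $c$ this happens for infinitely many dyadic $\eta$. A weak limit along such
a sequence is a nonzero measure of finite $a$-energy. By (\ref{Fb}) it is
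supported on $E$. Hence $\dim_HE\ge a$. \qed

\section{Spectrum and dimension}

Let $f$ be univalent in $\bD$. By the distortion theorem, the integral of
$|f'|^p$ over the circle of radius $1-2^{-n}$ is comparable to
$2^{-n}\sum|f'(z_Q)|^p$. Here $Q$ runs over the $2^n$ dyadic arcs of generation
$n$, and $z_Q$ is the point of modulus $1-2^{-n}$ on the radius through the
midpoint of $Q$. Since $\sum x_Q\le(\sum x_Q^s)^{1/s}$ for $x_Q\ge0$ and
$0<s\le1$,
\begin{equation}\label{lp}
\beta_f(p)+1\le\frac{\beta_f(sp)+1}{s},\qquad0<s\le1 .
\end{equation}

\medskip
\noindent{\bf Proof of Theorem \ref{T1}}\ \ The upper bound in 1) is Proposition
\ref{upper}. For $k\in\cK$ and dyadic $\eta$, Proposition \ref{typ} gives
\[
\bE|F'(z)|^p\ge\bE_{\bQ_z}\big[|F'(z)|^pN_1^{-1};\,G(\zeta)\big]
\ge\tfrac12\,\eta^{-p\chi+I+O(\va)}.
\]
The distortion theorem extends this to all small $\eta$, up to a constant. By
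(\ref{leg}) we obtain 1).

Proposition \ref{upper} and the Borel--Cantelli lemma give
$\beta_{F_t}(p)\le\beta(p)$ almost surely, for each $t\in(0,1]$ and all rational
$p$. By continuity this holds for all $p$. With (\ref{lp}) we get
$\beta_F\le\beta^*$. As $\beta(2)\le2-\alpha$, we also get
\[
|F_t'(z)|^2\le C(\omega,\va)\,\rho(z)^{\alpha-3-\va}\qquad\text{for every }\va>0 .
\]
So $F_t$ is H\"older continuous of every order $a<(\alpha-1)/2$.

Next we prove a zero-one law. Let $0<t\le1$. By Lemma \ref{height} with $k=1$ and
Fatou's lemma, almost surely $\int\rho(F_t(\zeta))^{-n}|d\zeta|<\infty$ for every
integer $n$. If $|F_t(\zeta_0)|=1$ at some point $\zeta_0$, then
$\rho(F_t(\zeta))\le C(\omega)|\zeta-\zeta_0|^a$, which contradicts this for
$n>1/a$. Hence $F_t(\bD)$ is relatively compact in $\bD$. Since
$F=F_{t,1}\circ F_t$ and $F_{t,1}$ is conformal in $\bD$, we obtain
\[
\beta_F=\beta_{F_t},\qquad \dim_H\partial F(\bD)=\dim_H\partial F_t(\bD).
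\]
This holds for every $t>0$. By the zero-one law for the germ of $\Pi$ at time
$0$, both quantities are almost surely constant.

Let $k\in\cK$ with $I<1$, and let $E$ be the set in Proposition \ref{set}. With
positive probability, $E$ meets at least $2^{n(1-I-C\va)}$ arcs of generation $n$
for all large $n$. On that event
\[
\beta_F(p)\ge p\chi-I-C(1+|p|)\va .
\]
By the zero-one law and (\ref{leg}), $\beta_F(p)\ge\beta^*(p)$ almost surely.
Both sides are continuous in $p$, so $\beta_F=\beta^*$ almost surely. If
$\beta(p)\ge|p|-1$, the Lipschitz property of $\beta$ gives
\[
\beta(sp)+1\ge\beta(p)+1-(1-s)|p|\ge s(\beta(p)+1),
\]
and so $\beta^*(p)=\beta(p)$. This proves 2).

The function $\beta(p)-p+1$ is convex and nonincreasing. By Lemma \ref{L2}, it is
positive at $1$ and negative at $2$. So it has exactly one zero $D$, and
$1<D<2$. We compute the dimension by arguments that are standard for H\"older
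domains (cf.\ \cite{M,GS}).

Let $p>D$. For an arc $Q$ of generation $n$ set $\delta_Q=2^{-n}|F'(z_Q)|$. As
$\beta_F(p)<p-1$, we have $\sum_Q\delta_Q^p<\infty$, the sum being over all
generations. Let $\zeta\in\partial\bD$ and let $Q_n$ be its arc of generation
$n$. By the H\"older continuity, the positive sequence $2^{an/2}\delta_{Q_n}$
tends to zero. So infinitely many of its terms dominate all the later ones. For
such $n$,
\[
|F(\zeta)-F(z_{Q_n})|\le C\sum_{j\ge n}\delta_{Q_j}\le C\delta_{Q_n}.
\]
Thus every point of $\partial F(\bD)$ lies in infinitely many of the discs with
centre $F(z_Q)$ and radius $C\delta_Q$. Hence $\dim_H\partial F(\bD)\le p$.

Let $0<p<D$. By (\ref{leg}) there is $k\in\cK$ with $p\chi-I>p-1$, that is,
$1-I>p(1-\chi)>0$. Take $\va$ small and let $E$ be as in Proposition \ref{set},
with the constant $C$ used there. For dyadic $d\le d_1$ set
$R=d^{1-\chi-C\va}$. For $\zeta\in E$ we have
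$|F(\zeta)-F((1-d)\zeta)|=O(R)$. Suppose that $\zeta_1,\dots,\zeta_n\in E$ are
$d$-separated and that their images lie in one disc of radius $R$. The discs of
radius $d/4$ about the points $(1-d)\zeta_j$ are disjoint. By Koebe's theorem,
their images contain disjoint discs of radius $cd^{1-\chi+C\va}$, all lying in
one disc of radius $O(R)$. Hence $n=O(d^{-4C\va})$. So the part of $E$ that is
mapped into a disc of radius $R$ can be covered by $O(d^{-4C\va})$ arcs of length
$d$. It follows that, with positive probability,
\[
\dim_H\partial F(\bD)\ge\dim_HF(E)\ge\frac{\dim_HE-4C\va}{1-\chi-C\va}>p .
\]
The zero-one law completes the proof. \qed

\section{The universal spectrum}

For a bounded univalent map we have $c\rho(z)\le|f'(z)|\le C/\rho(z)$. So $B$ is
$1$-Lipschitz and $0\le B(p)\le|p|$. Domains with a slit or with a sharp corner
show that $B(p)\ge|p|-1$. By taking suprema, (\ref{lp}) also holds for $B$.

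\medskip
\noindent{\bf Proof of Theorem \ref{T2}}\ \ Suppose that $\beta(p)>B(p)$ for some
$P$ and $\alpha$. Then $\beta(p)>|p|-1$, so Theorem \ref{T1} gives
$\beta_F(p)=\beta(p)>B(p)$ almost surely. This is impossible because $F$ is
bounded. Thus $\beta\le B$, and (\ref{ineq}) follows from Lemma \ref{L2}.

Let $0<\va<1$ and $\alpha=1+\va$. Choose an $\va$-dense set
$p_1,\dots,p_n$ in $[-M,M]$, and bounded univalent maps $G_j$ with $G_j(0)=0$ and
$\beta_{G_j}(p_j)>B(p_j)-\va$. The map $g_j(z)=1/G_j(1/z)$ sends $\{|z|>1\}$ onto
the complement of a continuum $K_j$. Near the unit circle, $|g_j'(z)|$ is
comparable to $|G_j'(1/z)|$.

Choose two points of $K_j$ at maximal distance from each other. Place two similar
copies of $K_j$ in $\bH$, so that each of these points is the lowest point of one
copy. We arrange the $2n$ copies inside the unit disc with disjoint horizontal
projections. Join the lowest point of each copy to $\R$ by a vertical segment.
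The union $P_0$ of all copies and segments is a particle. Let $\varphi$ be its
map.

Consider one copy of $K_j$, and compose $g_j$ with the corresponding similarity.
The preimage of the segment under $g_j$ ends at a single point of the unit
circle. The two copies of $K_j$ give different points, since their segments end
at different points of $K_j$ (Proposition 2.14 of \cite{P}). So the circle is the
union of two closed arcs, each avoiding one of these points, and one of the two
arcs carries the full exponent $\beta_{G_j}(p_j)$. For the corresponding copy,
$\varphi^{-1}\circ g_j$ extends by reflection to a conformal map near this arc,
and it sends the arc to a bounded real interval. By the distortion theorem, there
is therefore a bounded interval $S_j$ such that
\[
\int_y^{2y}\!\!\int_{S_j}|\varphi'(x+iv)|^{p_j}\,dx\,dv\ge y^{1-B(p_j)+\va}
\]
for infinitely many dyadic $y$. Let $\beta_j=B(p_j)-2\va$. If $\beta_j\ge0$, each
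of these strips contributes at least a fixed positive amount to
$\int e^{p_jb-\beta_jh}\,d\nu$, because $\im\varphi$ is bounded there and
$\alpha=1+\va$. Hence $\Psi(p_j,\beta_j)=\infty$ for $P_0$.

Approximate $\varphi$ by maps of finite forests as in Lemma \ref{L1}. The forests
lie in a fixed disc, so by (\ref{hb}) the integrands in (\ref{Psi}) have a common
integrable lower bound. By Fatou's lemma, some finite forest $P$ satisfies
$\Psi(p_j,\beta_j)>0$ for all $j$ with $\beta_j\ge0$. A dilation multiplies
$\Psi$ by a positive constant, so we may assume that $P$ lies in the unit disc.
For this particle, $\beta(p_j)\ge B(p_j)-2\va$ for all $j$. By the Lipschitz
property,
\[
\beta(p)\ge B(p)-4\va,\qquad|p|\le M .
\]
Since $\va$ and $M$ are arbitrary, this shows that the exponent in (\ref{ineq})
cannot be decreased.

It remains to pass to $\beta^*$. Let $|p|\le M$. If $s\ge1/(M+1)$, then
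(\ref{lp}) for $B$ gives
\[
\frac{\beta(sp)+1}s\ge\frac{B(sp)+1}s-4\va(M+1)\ge B(p)+1-4\va(M+1).
\]
If $s<1/(M+1)$, the left side exceeds $M+1\ge B(p)+1$. Thus
$\beta^*\ge B-4\va(M+1)$ on $[-M,M]$. Theorem \ref{T1} now gives 2), after
renaming $\va$. \qed\medskip

We end with the example of the vertical slit $P=[0,i]$. Here $\Phi_{\theta,r}$
attaches a radial slit at $e^{i\theta}$, and $-\log f_t'(0)$ is a subordinator
whose small jumps are those of an $\alpha/2$-stable one. In the capacity
parametrization, the evolution solves the radial Loewner equation with a pure
jump driving function. This function is constant on each interval that the
subordinator jumps over, and its values on these intervals are independent and
uniform. By (\ref{slit}), $\Psi(p,\beta)$ is a positive multiple of
\[
\int_0^\infty\!\!\int_0^\pi\left[
\Big(\frac{\sinh^2s+\cos^2\vartheta}{\sinh^2s+\sin^2\vartheta}\Big)^{p/2}
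\tanh^\beta s-1\right]
\frac{\sinh^2s+\sin^2\vartheta}{(\sinh s\,\sin\vartheta)^{2-\alpha}}\,d\vartheta\,ds .
\]
By Lemma \ref{L2}, $\beta(2)=2-\alpha$. By Theorem \ref{T1}, the Hausdorff
dimension of the boundary of the limiting Hastings--Levitov cluster is almost
surely the smallest $p\ge1$ for which this integral, taken with $\beta=p-1$, is
nonpositive. It lies strictly between $1$ and $2$.

\end{document}
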